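# Ball quotients and equality in the Miyaoka–Yau inequality for log canonical pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(X,\Delta)$ be a projective log canonical pair with $K_X+\Delta$ ample. We prove a Miyaoka–Yau inequality for arbitrary rational coefficients, and we show that equality forces the singular Kähler–Einstein metric to be complex hyperbolic. For standard coefficients, equality holds if and only if $(X,\Delta)$ is the Baily–Borel–Mok compactification of the quotient of the ball by a lattice. No further assumption is made on the singularities. This answers a question of Cadorel and extends the uniformization theorem from klt pairs to log canonical pairs.

## 1. Introduction

### Previous results

Yau [Y] proved that a projective $n$-manifold with ample canonical bundle satisfies $(2(n+1)c_2-nc_1^2)\cdot K^{n-2}\ge0$, with equality exactly for quotients of the ball $\mathbb B^n$. Simpson [Si] gave a proof using Higgs bundles. For singular varieties the following was known. Coefficients $1-1/m$, with $m\in\mathbb N\cup\{\infty\}$, are called *standard*.

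* **Klt singularities.** Uniformization is due to Greb–Kebekus–Peternell–Taji [GKPT1, GKPT2], and to Claudon–Graf–Guenancia [CGG] for pairs with standard coefficients. Zhang–Zhang–Zhang [ZZZ2] extended the non-abelian Hodge correspondence to Kähler klt spaces and treated big canonical divisors. Only cocompact lattices occur in these results.
* **Log canonical (lc) singularities.** Guenancia–Taji [GT] proved the inequality for minimal pairs with standard coefficients. Equality was understood for surfaces [Ko, KNS]. In higher dimension, Cadorel [Ca] proved uniformization for isolated singularities admitting a log resolution with all discrepancies equal to $-1$. He gave counterexamples with non-lc singularities, and asked whether log canonicity alone suffices.
* **Smooth log pairs and stacks.** There are uniformization criteria that assume polystability and equality for an auxiliary ample class [De, JL, CCP].
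* **Arbitrary coefficients.** Langer [La] proved an inequality for lc surfaces and predicted that equality should correspond to constant curvature. De Borbon–Spotti [BS] proposed weighting Chern classes by normalized volumes, and Li [Li] compared these weights with Langer's for cones. For normal crossing boundaries see also [JL, KE].

### Results

Throughout, $(X,\Delta=\sum a_i\Delta_i)$ is a complex projective lc pair of dimension $n\ge2$, with $a_i\in(0,1]\cap\mathbb Q$ and $H=K_X+\Delta$ ample. Put
$$\Sigma=\operatorname{Sing}X\cup\operatorname{Sing}(\operatorname{Supp}\Delta),\qquad X^\circ=X\setminus(\Sigma\cup\operatorname{Supp}\Delta).$$

Let $Z$ be a codimension two component of $\Sigma$. Set $\nu(Z)=0$ if the pair is not klt at the generic point of $Z$. Otherwise set
$$\nu(Z)=\tfrac14\inf_{\mathfrak a}\ \operatorname{lct}(X,\Delta;\mathfrak a)^2\operatorname{mult}(\mathfrak a),$$
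where $\mathfrak a\subset\mathcal O_{X,Z}$ runs over the ideals primary to the maximal ideal. This is Liu's formula [Liu] for one quarter of the normalized volume.

Take $L=mH$ very ample, and let $S$ be a general complete intersection of $n-2$ members of $|L|$. Define
$$e(S)=\chi(S\cap X^\circ)+\sum_i(1-a_i)\,\chi(S\cap\Delta_i\setminus\Sigma)+\sum_Z\nu(Z)\,\#(S\cap Z),$$
$$c_2(X,\Delta)\cdot L^{n-2}=e(S)-(n-2)H\cdot L^{n-1}-\tbinom{n-1}{2}L^n, \tag{1}$$
$$\mathrm{MY}(X,\Delta)=2(n+1)\,c_2(X,\Delta)\cdot H^{n-2}-nH^n .$$
Formula (1) is Gauss–Bonnet combined with adjunction. By (4) below, $\mathrm{MY}$ does not depend on $m$.

This extends the usual definitions. For standard coefficients, a klt pair is an orbifold at the general point of $Z$, with some isotropy group $G$, and then $\nu(Z)=1/|G|$. Indeed, passing to the orbifold chart preserves thresholds and multiplies multiplicities by $|G|$. On the chart, $\operatorname{lct}^2\cdot\operatorname{mult}\ge4$ by [dFEM], with equality for the ideal generated by the invariants vanishing to order at least $|G|$. So for klt pairs with standard coefficients, (1) is the orbifold Chern number. If $\Delta=0$ and $X$ is smooth in codimension two, it is the number used in [Ca].

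Let $\omega$ be the Kähler–Einstein metric of $(X,\Delta)$ constructed by Berman–Guenancia [BG].

**Theorem A.** *We have $\mathrm{MY}(X,\Delta)\ge0$. If equality holds, then:*

1. *$\omega$ has constant holomorphic sectional curvature on $X^\circ$;*
2. *$(X,\Delta)$ is klt outside a finite set, and in particular all $a_i<1$;*
3. *near each point of $\Delta_i\setminus\Sigma$ there are coordinates in which $\omega$ is the pullback of the metric of $\mathbb B^n$ by $(z_1^{1-a_i},z_2,\dots,z_n)$.*

For a lattice $\Gamma\subset PU(n,1)$, let $X_\Gamma$ be the Baily–Borel–Mok compactification of $\Gamma\backslash\mathbb B^n$. It is the normal projective variety obtained by adding finitely many cusps [Mok]. Let $\Delta_\Gamma$ be the branch divisor, with its standard coefficients.

**Theorem B.** *Suppose that $\Delta$ has standard coefficients, for example $\Delta=0$. Then $\mathrm{MY}(X,\Delta)=0$ if and only if $(X,\Delta)\cong(X_\Gamma,\Delta_\Gamma)$ for a lattice $\Gamma\subset PU(n,1)$. Every lattice occurs.*

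**Corollary C.** *Let $(Y_0,B)$ be a projective simple normal crossing pair of dimension $n\ge2$ with standard coefficients. Assume that $K_{Y_0}+B$ is big and that its log canonical model exists. Then*
$$\big(2(n+1)c_2(Y_0,B)-n\,c_1(Y_0,B)^2\big)\cdot\langle (K_{Y_0}+B)^{n-2}\rangle\ge0,$$
*and in case of equality the log canonical model is some $(X_\Gamma,\Delta_\Gamma)$.*

Here the positive product $\langle\cdot\rangle$ is computed by pulling back the ample class of the log canonical model to a common resolution.

For an example with non-standard coefficients, give weight $a\in(\frac12,\frac23]\cap\mathbb Q$ to the six lines through pairs of four general points of $\mathbb P^2$. Then
$$c_2=2-6(1-a)+3(1-a)^2+4(1-\tfrac{3a}2)^2=\tfrac13(6a-3)^2,$$
so equality holds. At $a=\frac23$ the four triple points become cusps. We do not prove a converse to Theorem A for non-standard coefficients.

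### Method

The known proofs for singular varieties first construct a flat bundle and then study its period map. At an lc singularity, the difficulty is to show that the resulting metric is complete. We instead compare Hermitian–Einstein metrics on the uniformizing Higgs bundle directly with conical approximations of $\omega$. The key estimate (6) bounds their difference by the Miyaoka–Yau defect. In the equality case the hyperbolic metric is therefore $\omega$ itself. Log canonicity implies that the potential of $\omega$ has zero Lelong numbers, and this forces the non-klt points to be cusps.

## 2. Conical approximations of the Kähler–Einstein metric

Fix a log resolution $\pi:Y\to X$ which is an isomorphism over $X\setminus\Sigma$, such that $E=\pi^{-1}(\Sigma)$ is the support of an effective $\pi$-anti-ample divisor. Let $\tilde\Delta$ be the strict transform of $\Delta$, and put $D=E+\operatorname{Supp}\tilde\Delta=\sum D_i$. Then $Y\setminus D=X^\circ$ and
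$$K_Y+\sum c_iD_i=\pi^*H,\qquad c_i\le1 .$$
Put $c_i^\pm=\max(\pm c_i,0)$, $\alpha=2\pi c_1(\pi^*H)$ and $V=\alpha^n$. Note that $D_i\cdot\alpha^{n-1}=0$ for $D_i\subset E$. Let $\omega_X\in\alpha$ be the pullback of a multiple of a Fubini–Study form.

Let $s_i$ be the canonical section of $\mathcal O(D_i)$, and let $s_D,s_E$ be the corresponding products. Choose numbers $m_i>0$ and metrics on the $\mathcal O(D_i)$, with curvature forms $\Theta_i$, such that $\tau_i=-\log|s_i|^2\ge1$ and $\omega_Y=\omega_X-\sum m_i\Theta_i$ is Kähler. Set
$$\psi_0=-\sum m_i\tau_i,\qquad \psi=\psi_0-b\sum\log\tau_i .$$
On $X^\circ$ we have $\omega_Y=\omega_X+i\partial\bar\partial\psi_0$. For small $b>0$, the form $\omega_P=\omega_X+i\partial\bar\partial\psi$ is a Kähler metric of Poincaré type, so $\omega_P^n\ge c\prod|s_i|^{-2}\tau_i^{-2}\,\omega_Y^n$.

Choose a smooth volume form $dV$ on $Y$ such that $\mu=\prod|s_i|^{-2c_i}dV$ satisfies $i\partial\bar\partial\log\mu=\omega_X$ on $X^\circ$. We write $\Box_\beta=\operatorname{tr}_\beta i\partial\bar\partial$ for the Laplacian of a Kähler metric $\beta$.

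**Proposition 2.1.** *Along a sequence $\varepsilon=1/k\to0$ there are Kähler metrics $\omega_\varepsilon=\omega_X+\varepsilon\omega_Y+i\partial\bar\partial\varphi_\varepsilon$ on $X^\circ$, with each $\varphi_\varepsilon$ bounded, such that:*

(a) *$\omega_\varepsilon$ is quasi-isometric to the model cone metric with angle $2\pi(1-(1-\varepsilon)c_i^+)$ along $D_i$;*

(b) *$\operatorname{Ric}\omega_\varepsilon\ge-\omega_\varepsilon-\eta_\varepsilon$, where $\eta_\varepsilon\ge0$ is smooth on $Y$ and $\int\eta_\varepsilon\wedge\omega_\varepsilon^{n-1}\to0$;*

(c) *$\omega_\varepsilon\to\omega=\omega_X+i\partial\bar\partial\varphi$ in $C^\infty_{loc}(X^\circ)$, where $\omega^n=e^\varphi\mu$, $\int_{X^\circ}\omega^n=V$, and*
$$\kappa\log|s_D|^2-C_\kappa\le\varphi\le C\qquad\text{for every }\kappa>0. \tag{2}$$

The estimates are of the kind used in [BG, GT]. We include the proof because we need this exact form.

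*Proof.* By [GP, Theorem A], a bounded solution of a Monge–Ampère equation with conical volume form along a normal crossing divisor is smooth off the divisor and defines a metric quasi-isometric to the model cone metric. Apply this to the bounded solution of
$$\omega_\varepsilon^n=e^{\varphi_\varepsilon}\mu_\varepsilon,\qquad \mu_\varepsilon=\prod|s_i|^{-2(1-\varepsilon)c_i^+}(|s_i|^2+\varepsilon)^{c_i^-}dV .$$
This gives (a). Put $\Theta_{i,\varepsilon}=\Theta_i+i\partial\bar\partial\log(|s_i|^2+\varepsilon)$, so that $\Theta_{i,\varepsilon}\ge-\frac{C\varepsilon}{|s_i|^2+\varepsilon}\omega_Y$. On $X^\circ$,
$$\operatorname{Ric}\omega_\varepsilon=-\omega_\varepsilon+\varepsilon\omega_Y+\varepsilon\sum c_i^+\Theta_i-\sum c_i^-\Theta_{i,\varepsilon}. \tag{3}$$

*Bounds for the potential.* We have $\int e^{\varphi_\varepsilon}\mu_\varepsilon\le C$. Jensen's inequality on a fixed ball in $X^\circ$, together with compactness of normalized quasi-psh functions, gives $\varphi_\varepsilon\le C$.

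For $0<\kappa\le1$, the function $\varphi_\varepsilon-\kappa\psi$ attains its minimum in $X^\circ$. At that point $\omega_\varepsilon\ge\kappa\omega_P$. Since $c_i\le1$, we have $\mu_\varepsilon\le C\prod|s_i|^{-2}dV$. Hence at the minimum
$$e^{\varphi_\varepsilon-\kappa\psi}\ge c\,\kappa^ne^{-\kappa\psi}\prod\tau_i^{-2}\ge c_\kappa>0.$$
So $\varphi_\varepsilon\ge\kappa\psi-C_\kappa$, uniformly in $\varepsilon$.

*Second order bound.* By (3), $\operatorname{Ric}\omega_\varepsilon\le C\omega_Y$. The Aubin–Yau inequality gives
$$\Box_{\omega_\varepsilon}\log\operatorname{tr}_{\omega_Y}\omega_\varepsilon\ge-C'\operatorname{tr}_{\omega_\varepsilon}\omega_Y.$$
Take $M\ge C'+1$ with $Mm_i>2$ for all $i$, and put $G=\log\operatorname{tr}_{\omega_Y}\omega_\varepsilon-M(\varphi_\varepsilon-\psi_0)$. By (a), $G\to-\infty$ at $D$. At a maximum of $G$ we get $\operatorname{tr}_{\omega_\varepsilon}\omega_Y\le Mn$, and the equation then gives $\operatorname{tr}_{\omega_Y}\omega_\varepsilon\le Ce^{\sum\tau_i}$ there. The lower bound with $\kappa=\frac12$ now yields $G\le C$.

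Thus the $\omega_\varepsilon$ are locally uniformly equivalent to $\omega_Y$ on $X^\circ$. By the Evans–Krylov and Schauder estimates, a subsequence converges smoothly to a solution of $\omega^n=e^\varphi\mu$ satisfying (2).

*No loss of mass.* Let $K\subset X^\circ$ be compact. For large $C$, a regularized maximum of $\varphi$ and $\kappa\psi_0+C$ equals the second function on $K$. By (2), it equals $\varphi$ near $D$. Stokes' theorem gives
$$\int_{X^\circ}\omega^j\wedge\omega_Y^{n-j}\ge(1-\kappa)^j\int_K\omega_X^j\wedge\omega_Y^{n-j}.$$
Let $\kappa\to0$ and exhaust $X^\circ$. With Fatou's lemma for the reverse inequality, the left side equals $\alpha^j\cdot[\omega_Y]^{n-j}$.

For $j=n$ this says that $\omega$ has full mass. Full mass solutions are unique by the comparison principle, so $\omega$ is the metric of [BG]. This proves (c).

For $j=n-1$ it says that the measures $\omega_Y\wedge\omega_\varepsilon^{n-1}$ lose no mass to $D$. Hence $\int\frac{\varepsilon}{|s_i|^2+\varepsilon}\omega_Y\wedge\omega_\varepsilon^{n-1}\to0$. If $c_i<0$, then $D_i\subset E$, so also $\int\Theta_{i,\varepsilon}\wedge\omega_\varepsilon^{n-1}\to0$. Therefore (b) holds with
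$$\eta_\varepsilon=C\varepsilon\omega_Y+\sum c_i^-\Big(\Theta_{i,\varepsilon}+\frac{C\varepsilon}{|s_i|^2+\varepsilon}\omega_Y\Big).\qquad\square$$

Since $\omega_\varepsilon$ has bounded potentials, integrals of smooth closed forms against its powers over $X^\circ$ are cohomological. We use this freely, also on orbifolds over $Y$.

**Lemma 2.2.** *Let $u:X^\circ\to[-\infty,\infty)$ be continuous and bounded above, and suppose it is smooth outside a proper analytic subset on which it equals $-\infty$. If $\Box_{\omega_\varepsilon}u\ge f$ and the negative part of $f$ is $\omega_\varepsilon^n$-integrable, then $\int f\,\omega_\varepsilon^n\le0$.*

*Proof.* For $\sigma>0$, the function $u_\sigma=u+\sigma\log|s_D|^2$ has compact superlevel sets. By Stokes' theorem, $\int_{\{u_\sigma>-R\}}\Box u_\sigma\,\omega_\varepsilon^n\le0$ for regular values $-R$. Let $R\to\infty$ and then $\sigma\to0$. $\square$

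## 3. Models of the cotangent sheaf

Consider a compact Kähler orbifold $\mathcal M$ with a holomorphic map $p:\mathcal M\to Y$ that is an isomorphism over $X^\circ$, such that $p^{-1}(D)$ has simple normal crossings. We require the local equations $z_i$ of the $D_i$ to have $N$-th roots in the orbifold charts, where $N\tilde\Delta$ is integral.

Suppose $B=\sum b_iD_i$ has coefficients in $[0,1]\cap\frac1N\mathbb Z$. Let $\Omega(B)$ be the bundle on $\mathcal M$ generated by $p^*\Omega_Y$ and the forms $z_i^{-b_i}dz_i$. Its first Chern class is $K_Y+B$. We suppress pullbacks of classes from the notation.

A **model** is such an $\mathcal M$ together with a locally free subsheaf $W\subset\Omega_{\mathcal M}(\log p^{-1}D)$ that equals $\Omega(\tilde\Delta)$ outside $p^{-1}(E)$. Every model satisfies $c_1(W)\cdot H^{n-1}=H^n$. Put
$$\mathrm{MY}(W)=\big(2(n+1)c_2(W)-nc_1(W)^2\big)\cdot H^{n-2}.$$

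**Proposition 3.1.** $\inf_W\mathrm{MY}(W)\le\mathrm{MY}(X,\Delta)$.

*Proof.* Fix $\sigma>0$. For each codimension two component $Z$ of $\Sigma$, we work over a Zariski neighbourhood $U$ of its generic point, which we shrink freely. For a divisor $P$ lying over $Z$, let $(P^2)_Z$ be the coefficient of $Z$ in the pushforward of $P^2$. This quadratic form is negative definite.

**Step 1: a partial resolution.** We claim there is a projective birational morphism $q:X'\to U$, an isomorphism over $U\setminus Z$, with $X'$ $\mathbb Q$-factorial and with the following properties. Here $\Delta'$ is the strict transform of $\Delta$ plus the reduced exceptional divisor.

* $(X',\Delta')$ is lc and $q^{-1}(Z)\subset\lfloor\Delta'\rfloor$.
* $P'=K_{X'}+\Delta'-q^*H$ is effective and $-\frac14(P'^2)_Z\le\nu(Z)+\sigma$.

If the pair is not klt along $Z$, take a crepant $\mathbb Q$-factorial dlt modification [KK, Theorem 3.1]. Then $P'=0$. If there is no exceptional divisor over $Z$, the pair is dlt and not klt along $Z$, so $Z\subset\lfloor\Delta\rfloor$.

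In the klt case choose $\mathfrak a$, with threshold $c$, such that $c^2\operatorname{mult}(\mathfrak a)\le4(\nu(Z)+\sigma)$. Let $F$ be a divisor computing $c$, so that its log discrepancy is $c\operatorname{ord}_F\mathfrak a$. For $c'<c$ close to $c$, the pair $(U,\Delta+c'\mathfrak a)$ is klt, and $F$ has log discrepancy less than one for it. By [BCHM, Corollary 1.4.3], some $\mathbb Q$-factorial $X'$ extracts exactly $F$.

The pair $(X',\Delta')$ is lc because $F$ is an lc place of $(U,\Delta+c\mathfrak a)$. Also $P'=c\operatorname{ord}_F(\mathfrak a)F$. On a higher resolution, the divisor of $\mathfrak a$ is the pullback of $\operatorname{ord}_F(\mathfrak a)F$ plus a divisor exceptional over $X'$. These two summands are orthogonal, so $\operatorname{mult}(\mathfrak a)\ge-\operatorname{ord}_F(\mathfrak a)^2(F^2)_Z$. This proves the claim.

**Step 2: the bundle.** Choose a log resolution $Y_1\to Y$, an isomorphism off $E$, that dominates each $X'$ over its $U$. Let $B_1$ be the strict transform of $\Delta$ plus the reduced preimage of $\Sigma$. Over $U$,
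$$K_{Y_1}+B_1=H+P+R,$$
where $P$ is the pullback of $P'$, and $R\ge0$ is exceptional over $X'$. Pass to the $N$-th root orbifold along $\operatorname{Supp}B_1$, with $N$ sufficiently divisible, and put $\mathcal V=\Omega(B_1)$.

Choose functions $t_1,\dots,t_{n-2}$ on $U$ that are étale coordinates on $Z$. By generic smoothness of the boundary strata over $Z$, their differentials span a trivial subbundle $\mathcal T\subset\mathcal V$ near the preimage of $Z$.

Let $\mathrm{Ex}$ be the exceptional locus of $Y_1\to X'$. Its image in $X'$ is generically finite over $Z$. So, after shrinking $U$, a positive multiple of $\lfloor\Delta'\rfloor$ has a single equation $f$ near that image. The form $df/f$ is a section of $\mathcal V$ near $\mathrm{Ex}$. It has nonzero residue along every component of $\mathrm{Ex}$, because $q^{-1}(Z)\subset\lfloor\Delta'\rfloor$. Hence $\mathcal T\oplus\mathcal O\,df/f$ is a subbundle of $\mathcal V$ near $\mathrm{Ex}$. Define
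$$W_1=\mathcal T+\mathcal V(-P/2),\qquad W=\mathcal T+\mathcal O(-P/2)\frac{df}f+\mathcal V(-P/2-R).$$
The first formula is used near the preimage of $Z$, and $W_1=\mathcal V$ elsewhere. The second is used near $\mathrm{Ex}$, and $W=W_1$ elsewhere. Both sheaves are locally free, and $\det W=\det\mathcal V(-P-R)=H$.

Do this for every $Z$. It defines $W$ over the complement of a subset of $X$ of codimension at least three. Extend it to a coherent subsheaf of $\mathcal V$. After further blowups over that subset, its pullback modulo torsion is locally free and the boundary has simple normal crossings. Root constructions and blowups preserve the Kähler property, so we obtain a model.

**Step 3: Chern numbers.** We compute on the preimage of the general surface $S$, which misses the last blowups. For a bundle $Q$ and an effective divisor $G$,
$$\operatorname{ch}_2(Q\otimes\mathcal O_G)=c_1(Q)\cdot G-\tfrac12\operatorname{rk}(Q)\,G^2.$$
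We have $\mathcal V/W_1=(\mathcal V/\mathcal T)\otimes\mathcal O_{P/2}$, where $\mathcal V/\mathcal T$ has rank two. The quotient $W_1/W$ is a line bundle on $R$ of class $H+P/2+R$. Since $H\cdot P=H\cdot R=P\cdot R=0$, we get
$$\operatorname{ch}_2(W)=\operatorname{ch}_2(\mathcal V)-\tfrac14P^2-\tfrac12R^2,\qquad c_1(W)^2=H^2=c_1(\mathcal V)^2-P^2-R^2 .$$
Hence $c_2(W)=c_2(\mathcal V)-\frac14P^2$. By Step 1, it remains to prove
$$c_2(X,\Delta)\cdot L^{n-2}=c_2(\mathcal V)\cdot L^{n-2}+\sum_Z\nu(Z)\,Z\cdot L^{n-2}. \tag{4}$$

Let $\mathcal V_S$ be the analogue of $\mathcal V$ for the preimage of $S$. The full logarithmic cotangent bundle of that surface has $c_2=\chi(S\cap X^\circ)$. It contains $\mathcal V_S$ with quotient $\bigoplus\mathcal O_{(1-a_i)\tilde\Delta_i}$, and the curves $\tilde\Delta_i$ are disjoint on it. The formula for $\operatorname{ch}_2$ and adjunction give
$$c_2(\mathcal V_S)=\chi(S\cap X^\circ)+\sum(1-a_i)\chi(S\cap\Delta_i\setminus\Sigma).$$
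Now (4) follows from (1) and the conormal sequence $0\to\mathcal O(-L)^{n-2}\to\mathcal V|_S\to\mathcal V_S\to0$. $\square$

## 4. The comparison estimate

**Theorem 4.1.** *Every model has $\mathrm{MY}(W)\ge0$. If $\inf_W\mathrm{MY}(W)=0$, then $\omega$ has constant holomorphic sectional curvature.*

We first record a pointwise identity. Let $g$ be a Hermitian metric on $TX^\circ$, identified with its $(1,1)$-form, and let $R^g$ be its Chern curvature. Define an endomorphism-valued $(1,1)$-form by
$$\mathcal E_g(\xi,\bar\xi)v=R^g(\xi,\bar\xi)v+\frac{|\xi|_g^2\,v+g(v,\xi)\,\xi}{n+1}.$$
For Kähler $g$, the equation $\mathcal E_g=0$ says that $g$ is locally isometric to the ball metric $-(n+1)i\partial\bar\partial\log(1-|z|^2)$. In general,
$$i\operatorname{tr}\mathcal E_g=g-i\partial\bar\partial\log\det g.$$

Let $\beta$ be a Kähler metric and put $t=\operatorname{tr}_\beta g$. Let $e_a$ be a $\beta$-orthonormal frame diagonalizing $g$, with eigenvalues $\lambda_a$. The Chern–Lu formula for the identity map $(TX^\circ,\beta)\to(TX^\circ,g)$ reads
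$$\Box_\beta t=|\nabla\mathrm{id}|^2+\sum_a\lambda_a\operatorname{Ric}(\beta)_{a\bar a}+\frac{t^2+|g|_\beta^2}{n+1}-\sum_a g\big((\Lambda_\beta\mathcal E_g)e_a,e_a\big). \tag{5}$$
Moreover $|\partial t|^2\le t\,|\nabla\mathrm{id}|^2$.

*Proof of Theorem 4.1.* Fix a model $(\mathcal M,W)$. For $\varepsilon=1/k$ as in Proposition 2.1, let $\mathcal M_k\to\mathcal M$ be the $k$-th root orbifold along the boundary. Put $W_k=W(-\varepsilon p^*D)$. Then $W_k\subset\Omega_{\mathcal M_k}$. Below, $o(1)$ refers to $k\to\infty$ with the model fixed.

There is an integer $\ell$, independent of $k$, with $W\subset\Omega(\tilde\Delta)(\ell p^*E)$. By Proposition 2.1(a), the generators of $\Omega(\tilde\Delta)$ have $\omega_\varepsilon$-norm at most $C_k|s_D|^{-\varepsilon}$. Therefore:

$(*)$ *local generators of $W_k$ have $\omega_\varepsilon$-norm at most $C_k|s_E|^{-\ell}$.*

**Step 1: semistability.** This step follows the argument of [GT]. Let $F\subset W_k$ be saturated of rank $r$. Give $\det F$ a smooth metric, with curvature form $\Theta_F$. Let $\varsigma$ be the induced section of $\bigwedge^rW_k\otimes(\det F)^{-1}$, and measure it on $X^\circ$ using $\omega_\varepsilon$. The Bochner formula and Proposition 2.1(b) give
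$$\Box_{\omega_\varepsilon}\log|\varsigma|^2\ge\operatorname{tr}_{\omega_\varepsilon}\Theta_F-r(1+\operatorname{tr}_{\omega_\varepsilon}\eta_\varepsilon).$$
By $(*)$, Lemma 2.2 applies to $\log|\varsigma|^2+r\ell\log|s_E|^2$. Since $E\cdot\alpha^{n-1}=0$, we get, uniformly in $F$,
$$2\pi c_1(F)\cdot[\omega_\varepsilon]^{n-1}\le rV/n+o(1).$$
Also $2\pi c_1(W_k)\cdot[\omega_\varepsilon]^{n-1}=V+o(1)$.

**Step 2: a smooth background metric.** The cone angles of $\omega_\varepsilon$ are at least $2\pi/k$. So $\omega_\varepsilon$ has bounded coefficients in the charts of $\mathcal M_k$, and $\varphi_\varepsilon$ is $C^1$ there.

Fix a Kähler form $\varpi$ on $\mathcal M_k$ and a small $\delta>0$. Mollify $\varphi_\varepsilon$ using a partition of unity. The terms containing derivatives of the partition tend to zero uniformly, since $\varphi_\varepsilon$ is $C^1$. We obtain smooth Kähler forms in the class $[\omega_\varepsilon]+\delta[\varpi]$. They lie between $\delta\varpi/2$ and $C_k\varpi$, and they converge to $\omega_\varepsilon+\delta\varpi$ in $C^\infty_{loc}(X^\circ)$.

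Choose first $\delta=\delta_k$ and then the mollification parameter sufficiently small. The resulting metrics $\omega'_k$ have the following properties.

* $\omega_k'\to\omega$ in $C^\infty_{loc}(X^\circ)$.
* $\int(\operatorname{tr}_{\omega'_k}\omega_\varepsilon)^{2n-2}(\omega'_k)^n\le C_0$, with $C_0$ independent of $k$ and of the model. This follows by dominated convergence, since $\operatorname{tr}_{\omega_\varepsilon+\delta\varpi}\omega_\varepsilon\le n$.
* The estimates of Step 1 hold with $[\omega'_k]$ in place of $[\omega_\varepsilon]$, and the Chern numbers of $W_k$ change by $o(1)$.

For the last property, note that for fixed $k$ the numbers $c_1(F)\cdot[\omega_X+\varepsilon\omega_Y]^{j}[\varpi]^{n-1-j}$ are bounded above uniformly in $F$, by the Chern–Weil formula for subsheaves.

**Step 3: Hermitian–Einstein metrics.** Give $W_k\oplus\mathcal O$ Simpson's Higgs field $\theta(w,c)=(0,1)\otimes w$. Its nonzero proper saturated Higgs subsheaves are the sheaves $F\oplus\mathcal O$ with $0\le r=\operatorname{rk}F<n$. Since $\frac{r}{n(r+1)}<\frac1{n+1}$, this Higgs bundle is $\omega'_k$-stable for large $k$.

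We use Simpson's theorem [Si, Theorem 1 and Proposition 3.4], whose orbifold version is in [ZZZ1, §3]. It says that a stable Higgs bundle of rank $n+1$ on a compact Kähler orbifold has a Hermitian–Einstein metric $h$, unique up to a scalar. Moreover, the squared $L^2$ norm of the trace-free Hitchin–Simpson curvature is a universal positive multiple of $2(n+1)c_2-nc_1^2$, evaluated on the $(n-2)$-th power of the Kähler class.

The automorphism $\operatorname{diag}(1,-1)$ changes $\theta$ to $-\theta$, which leaves the equation unchanged. By uniqueness, $h=h_W\oplus h_{\mathcal O}$. On $X^\circ$, let $g_0$ be the metric on $TX^\circ$ dual to $h_W/h_{\mathcal O}$, and put $g_k=(n+1)g_0$.

On the dual bundle $TX^\circ\oplus\mathcal O$, the commutator $[\theta_\xi,\theta_\xi^*]$ has diagonal blocks $g_0(\cdot,\xi)\xi$ and $-|\xi|^2_{g_0}$. It follows that $\mathcal E_{g_k}$ is the first diagonal block of the Hitchin–Simpson curvature minus the second times the identity. Thus
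$$\Lambda_{\omega_k'}\mathcal E_{g_k}=0,\qquad\int|\mathcal E_{g_k}|^2_{\omega_k',g_k}(\omega_k')^n\le C_n\,\mathrm{MY}(W)+o(1).$$
In particular $\mathrm{MY}(W)\ge0$.

**Step 4: comparison with $\omega_\varepsilon$.** Put $t=\operatorname{tr}_{\omega_\varepsilon}g_k$. We claim that
$$\int_{X^\circ}\frac{|g_k-\omega_\varepsilon|_{\omega_\varepsilon}^2}{1+t}\,\omega_\varepsilon^n\le C\sqrt{\mathrm{MY}(W)}+o(1), \tag{6}$$
with $C$ independent of the model.

Apply (5) with $\beta=\omega_\varepsilon$, and use the identity
$$t^2+|g_k|^2-(n+1)t=(t-n)(1+t)+|g_k-\omega_\varepsilon|^2 .$$
We obtain
$$\Box_{\omega_\varepsilon}\log(1+t)\ge\frac{t-n}{n+1}+\frac{|g_k-\omega_\varepsilon|^2}{(n+1)(1+t)}-\operatorname{tr}_{\omega_\varepsilon}\eta_\varepsilon-|\Lambda_{\omega_\varepsilon}\mathcal E_{g_k}|_{g_k}. \tag{7}$$
By $(*)$, the function $\log(1+t)+\ell\log|s_E|^2$ is bounded above. So Lemma 2.2 shows that the integral of the right side of (7) is at most $o(1)$.

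The term $\operatorname{tr}\eta_\varepsilon$ integrates to $o(1)$. For the last term we have pointwise
$$|\Lambda_{\omega_\varepsilon}\mathcal E_{g_k}|\,\omega_\varepsilon^n\le C_n|\mathcal E_{g_k}|_{\omega'_k,g_k}(\operatorname{tr}_{\omega'_k}\omega_\varepsilon)^{n-1}(\omega'_k)^n .$$
By Cauchy–Schwarz and Steps 2 and 3, its integral $I_k$ is at most $C\sqrt{\mathrm{MY}(W)}+o(1)$.

Finally, $i\partial\bar\partial\log\det g_k$ extends to a smooth representative of $2\pi c_1(W_k)$. The formula for $\operatorname{tr}\mathcal E_{g_k}$ therefore gives
$$\int(t-n)\,\omega_\varepsilon^n=n\big(2\pi c_1(W_k)-[\omega_\varepsilon]\big)\cdot[\omega_\varepsilon]^{n-1}+O(I_k)=o(1)+O(I_k).$$
This proves (6).

**Step 5: the limit.** Suppose $\inf\mathrm{MY}(W)=0$. Choose a sequence of models with $\mathrm{MY}(W)\to0$, and for each a sufficiently large $k$. We get metrics $g_j$ and $\omega_j'$ on $X^\circ$ such that $\omega'_j\to\omega$ locally smoothly, $\Lambda_{\omega'_j}\mathcal E_{g_j}=0$, $\|\mathcal E_{g_j}\|_{L^2}\to0$, and the left side of (6) tends to zero. The rest of the argument takes place in a coordinate ball $\{|z|<\rho\}\Subset X^\circ$, which we shrink as needed.

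Put $t_j=\operatorname{tr}_{\omega_j'}g_j$. By (5),
$$\Box_{\omega_j'}t_j\ge|\nabla\mathrm{id}|^2-Ct_j+\frac{t_j^2}{n+1}. \tag{8}$$
Hence $\Box\log t_j\ge-C+t_j/(n+1)$. The maximum principle applied to $(\rho^2-|z|^2)^2t_j$ bounds $t_j$ locally uniformly. Then (6) gives $g_j\to\omega$ in $L^2_{loc}$.

The function $\log(\det g_j/\det\omega'_j)$ is bounded above and tends to zero in measure. Its Laplacian is $t_j+\operatorname{Scal}(\omega_j')$, which is bounded. By Harnack's inequality the function is locally bounded below. So $g_j$ is locally uniformly equivalent to $\omega$.

Integrating (8) against a cutoff function now bounds $g_j$ in $W^{1,2}_{loc}$. Thus the connection matrices $g_j^{-1}\partial g_j$ converge weakly in $L^2_{loc}$ to those of $\omega$. It follows that $\mathcal E_{g_j}\to\mathcal E_\omega$ as distributions, so $\mathcal E_\omega=0$. $\square$

Proposition 3.1 and Theorem 4.1 prove the inequality and part 1 of Theorem A.

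## 5. The hyperbolic structure at the boundary

In this section we assume only that $\omega$ has constant holomorphic sectional curvature. It then has a multivalued developing map $\mathrm{dev}:X^\circ\to\mathbb B^n$, a holomorphic local isometry with holonomy in $PU(n,1)$.

Let $T_i$ be the holonomy around $D_i$, defined up to conjugacy. By the Schwarz lemma, small loops around $D_i$ have length tending to zero. So $T_i$ is elliptic (possibly trivial) or parabolic. Let $D_\infty$ be the union of those $D_i$ with $T_i$ parabolic.

The next lemma is an elementary form of the nilpotent orbit theorem (compare [Ca]), combined with the bound (2).

**Lemma 5.1.** *Let $U$ be a small polydisc centred at $y\in D$, with $D\cap U=\{z_1\cdots z_l=0\}$. After composing $\mathrm{dev}$ with an isometry, we can write $\omega=-(n+1)i\partial\bar\partial\log r$ on $U\setminus D$, where $r$ is as follows.*

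(i) *If $y\notin D_\infty$, then $\mathrm{dev}=(z^{\lambda_1}f_1,\dots,z^{\lambda_n}f_n)$, with $\lambda_a\in[0,1)^l$ and $f_a$ holomorphic on $U$. The function $r=1-|\mathrm{dev}|^2$ is continuous and positive on $U$.*

(ii) *If $y\in D_\infty$, write $\mathrm{dev}=(u,w)$ in the Siegel domain $\{\operatorname{Im}w>|u|^2\}$ whose point at infinity is fixed by the local holonomy. Then*
$$r=\operatorname{Im}w-|u|^2=-\sum b_i\log|z_i|^2+(\text{a continuous function on }U),$$
*where $b_i\ge0$, and $b_i>0$ exactly when $D_i\subset D_\infty$.*

*In both cases*
$$\varphi=h-(n+1)\log r, \tag{9}$$
*where $h$ is smooth on $U$ and $\omega_X+i\partial\bar\partial h=0$.*

*Proof.* The local holonomies $T_1,\dots,T_l$ commute. If all are elliptic, they have a common fixed point, which we move to $0$. Diagonalize them simultaneously. Then $\mathrm{dev}$ has the form in (i), and each $f_a$ extends to $U$ because $\mathrm{dev}$ is bounded. The continuous psh function $|\mathrm{dev}|^2$ is less than $1$ on $U$ by the maximum principle.

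Suppose that some $T_i$ is parabolic. All the $T_j$ fix its unique fixed point, which we move to infinity. None is loxodromic, so each has the form
$$(u,w)\mapsto\big(A_ju+v_j,\ w+2i\langle A_ju,v_j\rangle+i|v_j|^2+x_j\big),\qquad A_j\in U(n-1),\ x_j\in\mathbb R.$$
Thus $r$ is single-valued. The negative psh function $-r$ extends across $D$. Hence $i\partial\bar\partial|u|^2$ has locally finite mass, which means that $du$ is locally $L^2$.

Diagonalize the $A_j$ and expand
$$du_a=\sum_m z^m\sum_jc_{m,j}\frac{dz_j}{z_j},$$
where $m$ runs over a coset of $\mathbb Z^n$ in $\mathbb R^n$. Square integrability gives $m_j>0$ whenever $c_{m,j}\ne0$. Closedness gives $m_ic_{m,j}=m_jc_{m,i}$. So each nonzero term is a multiple of $d(z^m)$ with $m\ge0$ and $m\neq0$.

After a Heisenberg translation, $u_a$ is therefore a convergent sum of such monomials. Then $|u|^2$ is single-valued and continuous on $U$, and all $v_j$ vanish. Now $\operatorname{Im}w$ is a positive single-valued pluriharmonic function on $U\setminus D$. It thus equals $-\sum b_j\log|z_j|^2$ plus a pluriharmonic function on $U$, with $b_j\ge0$. We have $|x_j|=4\pi b_j$, and $T_j$ is parabolic exactly when $x_j\ne0$. This proves (ii).

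Finally, let $\phi_U$ be a smooth local potential of $\omega_X$. The function $\phi_U+\varphi+(n+1)\log r$ is pluriharmonic on $U\setminus D$. By (2) and the form of $r$, its absolute value is at most $\kappa\big|\log|s_D|^2\big|+C_\kappa$ for every $\kappa>0$. So it extends pluriharmonically to $U$. This gives (9). $\square$

In particular, $\varphi$ extends to a continuous $\omega_X$-psh function $Y\to[-\infty,\infty)$ with $\{\varphi=-\infty\}=D_\infty$.

**Proposition 5.2.** *The set $\mathcal C=\pi(D_\infty)$ is finite, $D_\infty=\pi^{-1}(\mathcal C)$, and $(X,\Delta)$ is klt outside $\mathcal C$. On the intersection of $X^\circ$ with a neighbourhood of $\mathcal C$, there is a function with bounded $\omega$-gradient that tends to $+\infty$ at $\mathcal C$.*

*Proof.* Near a point of $D_i\subset D_\infty$, the function $r$ of Lemma 5.1(ii) is determined up to a positive factor by the fixed point of $T_i$. Normalize it by $b_i=1$. The functions $h$ of (9) then glue along $D_i$. So the semipositive form $\omega_X|_{D_i}$ is $\partial\bar\partial$-exact on the compact manifold $D_i$. It therefore vanishes, and $h$ is constant on $D_i$. Since $H$ is ample, $\pi(D_i)$ is a point.

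The function $\varphi$ is psh on each fibre of $\pi$. Fibres are compact and connected, so $\varphi$ is constant on each of them, possibly equal to $-\infty$. This gives $D_\infty=\pi^{-1}(\mathcal C)$.

Off $D_\infty$ the function $\varphi$ is locally bounded, and $\int e^\varphi\mu<\infty$. So $c_i<1$ for every $D_i\not\subset D_\infty$. This is the klt assertion.

In each chart centred on $D_\infty$, the function $h$ is constant on the connected set $D_\infty\cap U$. Rescale $r$ so that this constant is zero. With this normalization the functions $r$ glue along all of $D_\infty$, and $r\to+\infty$ there. Locally, $\log r$ is a fixed multiple of the pullback of a Busemann function of the ball. So its gradient has constant norm. $\square$

This proves part 2 of Theorem A. Since $n\ge2$, it also shows that $D_\infty\subset E$.

*Proof of part 3 of Theorem A.* Along the connected manifold $\tilde\Delta_i\setminus E$ we are in case (i) of Lemma 5.1, with $l=1$. Let $d$ be the number of exponents $\lambda_a$ equal to zero. It is the dimension of the fixed locus of the holonomy, so it does not depend on the point. By (9), the restriction of $\varphi$ to $\tilde\Delta_i\setminus E$ is smooth, and there
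$$\omega_X+i\partial\bar\partial\varphi=-(n+1)i\partial\bar\partial\log\Big(1-\sum_{\lambda_a=0}|f_a|^2\Big).$$
This form has rank at most $d$.

Using sections of a multiple of $H$ that generate the ideal of $\Sigma$, choose an $\omega_X$-psh function $\psi_E$ that is smooth off $E$ and has logarithmic poles along $E$. By (9), $\varphi$ has at most log-log poles, all contained in $E$. So $\varphi-\psi_E/2$ attains a minimum on $\tilde\Delta_i\setminus E$. At that point the form above is at least $\omega_X/2>0$. Hence $d\ge n-1$.

We may therefore write $\mathrm{dev}=(z_1^\lambda f_1,f_2,\dots,f_n)$ with $0\le\lambda<1$. Its Jacobian is $z_1^{\lambda-1}J$, where
$$J\,dz_1\wedge\dots\wedge dz_n=(\lambda f_1dz_1+z_1df_1)\wedge df_2\wedge\dots\wedge df_n.$$
Since $\omega^n=e^\varphi\mu$ with $\varphi$ bounded here, $|z_1^{\lambda-1}J|$ is comparable to $|z_1|^{-a_i}$. As $0<a_i<1$, this forces $\lambda=1-a_i$, and $J$ is a unit. So $f_1$ is a unit, and $(z_1f_1^{1/\lambda},f_2,\dots,f_n)$ are the required coordinates. $\square$

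## 6. Uniformization

**Proposition 6.1.** *If $\Delta$ has standard coefficients and $\omega$ has constant holomorphic sectional curvature, then $(X,\Delta)\cong(X_\Gamma,\Delta_\Gamma)$ for a lattice $\Gamma$.*

*Proof.* **Orbifold charts.** Let $x\in X\setminus\mathcal C$, so that the pair is klt at $x$. The local index one cover of $K_X+\Delta$ is klt. It is étale over $X^\circ$ and ramified to order $1/(1-a_i)$ along $\Delta_i$.

By Braun's theorem [Br], the smooth locus of a suitable small neighbourhood of a klt point has finite fundamental group. Composing the index one cover with the corresponding cover, we obtain a finite map $q:U'\to U$ from a normal space onto a neighbourhood of $x$. The set $U''=q^{-1}(U\setminus\Sigma)$ is a simply connected manifold and an orbifold cover of $(U\setminus\Sigma,\Delta)$. It is thus the universal orbifold cover, and $q$ is Galois.

By the coordinates found in §5, $q^*\omega$ extends to a smooth hyperbolic metric on $U''$. Its developing map is a single-valued local biholomorphism $f:U''\to\mathbb B^n$. By normality and the maximum principle, it extends to a holomorphic map $f:U'\to\mathbb B^n$.

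The commuting vector fields $\partial_a=\partial/\partial f_a$ extend, again by normality, to derivations of $\mathcal O_{U'}$. For $x'\in U'$, consider the Taylor map
$$\widehat{\mathcal O}_{U',x'}\to\mathbb C[[T_1,\dots,T_n]],\qquad v\mapsto\sum_m(\partial^mv)(x')\,\frac{T^m}{m!}.$$
It is a local homomorphism sending $f_a-f_a(x')$ to the variable $T_a$, so it is surjective. Its source is a domain of dimension $n$, so it is an isomorphism. Thus $U'$ is smooth and $f$ is a local biholomorphism everywhere. Hence $(X\setminus\mathcal C,\Delta,\omega)$ is a complex hyperbolic orbifold.

**Completeness.** In each orbifold chart the complement of $X^\circ$ is a proper analytic subset. So the function of Proposition 5.2 extends across it, with the same local Lipschitz constant. This function tends to $+\infty$ at $\mathcal C$, so every path tending to $\mathcal C$ has infinite length. Since $X$ is compact, the orbifold is complete.

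A complete orbifold locally modelled on $\mathbb B^n$ is the quotient of $\mathbb B^n$ by a discrete group $\Gamma$ [Th, §13.3]. Its volume is finite, so $\Gamma$ is a lattice.

Finally, $X$ and $X_\Gamma$ are normal compactifications of the same space by finitely many points. In both, the added points correspond bijectively to the ends of that space. So the identification extends to a homeomorphism, which is biholomorphic by Riemann's extension theorem. $\square$

*Proof of Theorem B.* If $\mathrm{MY}(X,\Delta)=0$, apply Theorem A and Proposition 6.1.

Conversely, let $\Gamma$ be any lattice. It has a torsion-free normal subgroup $\Gamma'$ of finite index whose quotient has a smooth toroidal compactification $(Y',D')$. Moreover, $K_{Y'}+D'$ is the pullback of the ample divisor $K_{X_{\Gamma'}}$ [Mu, Mok]. So $X_{\Gamma'}$ is lc, and it is not klt at the cusps. Since $K_{X_{\Gamma'}}$ is the pullback of $K_{X_\Gamma}+\Delta_\Gamma$, the pair $(X_\Gamma,\Delta_\Gamma)$ has the same properties and its log canonical divisor is ample.

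If $n\ge3$, the surface $S$ misses the cusps and is a compact suborbifold. By the orbifold Gauss–Bonnet theorem, (1) is the integral over $S$ of the second Chern form of the hyperbolic metric. The Chern forms of that metric satisfy $2(n+1)c_2=nc_1^2$ pointwise, so $\mathrm{MY}=0$.

If $n=2$, then (1) is the orbifold Euler characteristic of $\Gamma\backslash\mathbb B^2$. The equality $\mathrm{MY}=0$ is then the Hirzebruch–Mumford proportionality $3\chi(Y'\setminus D')=(K_{Y'}+D')^2$, divided by $[\Gamma:\Gamma']$. See [Mu], and [De] for general lattices. $\square$

*Proof of Corollary C.* The definition of a model and §§2, 4, 5 remain valid if $\Sigma$ is enlarged to any closed subset of codimension at least two. So does Proposition 6.1.

Let $(X,\Delta)$ be the log canonical model. The map $Y_0\dashrightarrow X$ is a birational contraction. So we can enlarge $\Sigma$ until $(X\setminus\Sigma,\Delta)$ is an open subset of $(Y_0,B)$. Choose $Y$ to dominate $Y_0$. On a root orbifold of $(Y,D)$, the pullback $W$ of the orbifold cotangent bundle of $(Y_0,B)$ is a model, and $\mathrm{MY}(W)$ is the number in the statement. Apply Theorem 4.1 and Proposition 6.1. $\square$
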